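# Linearization of random $C^{1+\alpha}$ diffeomorphisms of irreducible symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dolgopyat–Krikorian and DeWitt proved that smooth random perturbations of isometries of a compact rank one symmetric space are conjugate to isometries if their Lyapunov exponents vanish. We prove this for irreducible symmetric spaces of compact type and arbitrary rank, and for perturbations that are only $C^{1+\alpha}$ and $C^{1+\alpha}$-small. The random system may also contain diffeomorphisms far from any isometry. The result fails on reducible symmetric spaces, and it fails in class $C^1$. The proof does not use a KAM scheme. It also gives stable minimality and stable ergodicity without an invariant volume.

## 1. Introduction

Let $M$ be a closed connected smooth Riemannian manifold of dimension $d\ge2$. Write $\mathrm{Iso}$ for its isometry group and $\mathrm{Iso}^\circ$ for the identity component. A tuple of isometries $(R_1,\dots,R_m)$ is *generating* if the closed group it generates contains $\mathrm{Iso}^\circ$.

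Given finitely many diffeomorphisms with positive probabilities, we compose them independently at random. Each ergodic stationary measure $\mu$ then has Lyapunov exponents $\lambda_1(\mu)\ge\dots\ge\lambda_d(\mu)$.

### Previous results

Dolgopyat and Krikorian [DK] proved the following theorem for spheres. DeWitt [D] repaired a gap in their argument and extended it to all isotropic manifolds, that is, to the compact symmetric spaces of rank one.

> Let $M$ be isotropic and $(R_1,\dots,R_m)$ generating. There is $k_0=k_0(M)$ with the following property. Suppose that the $f_i$ are $C^\infty$ and sufficiently $C^{k_0}$-close to the $R_i$, and that $\lambda_d(\mu_n)\to0$ for some ergodic stationary measures $\mu_n$ of the uniform random walk. Then the $f_i$ are simultaneously $C^\infty$ conjugate to isometries.

To my knowledge this is still the strongest linearization theorem of its kind. Its proof is a KAM iteration, and it uses the transitivity of $\mathrm{Iso}$ on tangent directions.

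For volume-preserving perturbations on $S^d$ that are small in a high $C^k$ norm, the theorem has led to two further results.

- Volume is ergodic. This is due to [DK] for even $d$, and to DeWitt, Dolgopyat and Zhang [DDZ] for all $d\ge2$.
- The law of the uniform walk started at $x$ converges to volume unless $x$ has a finite orbit. This is due to Bénard and Zhang [BZ].

Without an invariant volume, Fakhari, Nassiri and Rajabzadeh [FNR] proved stable ergodicity for certain groups containing locally expanding maps. Their criterion does not apply to groups of isometries.

### New results

Call $M$ *strongly isotropy irreducible* if $\mathrm{Iso}$ is transitive and the identity component of a point stabilizer acts irreducibly on the tangent space. This class contains every irreducible symmetric space of compact type. Examples are the isotropic manifolds, the complex Grassmannians, $SU(n)/SO(n)$, and the compact simple Lie groups. It also contains infinite families of non-symmetric spaces [W].

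**Theorem A.** *Let $M$ be strongly isotropy irreducible, $(R_1,\dots,R_m)$ generating, and $0<\alpha<1$. There is $\varepsilon>0$ with the following property. Let $f_1,\dots,f_m$ be $C^{1+\alpha}$ diffeomorphisms with $d_{C^{1+\alpha}}(f_i,R_i)<\varepsilon$. Let $f_{m+1},\dots,f_\ell$, where $\ell\ge m$, be arbitrary $C^1$ diffeomorphisms. Give $f_1,\dots,f_\ell$ any positive probabilities $p_1,\dots,p_\ell$. Then the following are equivalent.*

1. *$\sup_\mu\lambda_d(\mu)\ge0$, where $\mu$ ranges over the ergodic stationary measures.*
2. *The maps $f_1,\dots,f_\ell$ preserve a common probability measure on the projective tangent bundle $\mathbb PTM$.*
3. *There is a $C^1$ diffeomorphism $h$ with $hf_ih^{-1}\in\mathrm{Iso}$ for all $i\le\ell$.*

*In that case $h$ can be chosen with two more properties. The maps $hf_ih^{-1}$, $i\le m$, generate the same closed group as the $R_i$. If $f_1,\dots,f_m$ are $C^r$, with $1+\alpha\le r\le\infty$, then $h$ is $C^s$ for every $s<r$.*

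Taking $M$ isotropic, $\ell=m$ and $r=\infty$ recovers the theorem of [DK, D], with $k_0=2$ in every dimension.

**Theorem B.** *Let $G$ be the closed group generated by isometries $R_1,\dots,R_m$. Suppose that $G$ is transitive and that the identity component of a point stabilizer in $G$ fixes no nonzero tangent vector. Let $0<\alpha<1$. If the $f_i$ are sufficiently $C^{1+\alpha}$-close to the $R_i$, then the group $\Gamma=\langle f_1,\dots,f_m\rangle$ has the following properties.*

1. *Every orbit is dense.*
2. *Every measurable set that is invariant modulo null sets has zero or full volume.*
3. *There is at most one invariant probability measure. If it exists, it has a positive Hölder density.*

Theorem B applies to generating tuples on all symmetric spaces of compact type. On spheres, it extends the stable ergodicity theorem of [DK, DDZ] to $C^{1+\alpha}$ perturbations that need not preserve volume. It also excludes the finite orbits in the sphere theorem of [BZ]. In their setting, the walk therefore equidistributes from every point, and volume is the only stationary measure.

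**Theorem C (sharpness).**

1. *Let $M$ be a reducible symmetric space of compact type. Every tuple in $\mathrm{Iso}^\circ$ has arbitrarily $C^\infty$-small volume-preserving perturbations whose exponents all vanish, but which are not topologically conjugate to isometries.*
2. *Every tuple $(R_i)$ as in Theorem A has arbitrarily $C^1$-small perturbations of class $C^1$ whose exponents all vanish, but which are not bi-Lipschitz conjugate to isometries.*

Thus, for generating tuples in $\mathrm{Iso}^\circ$, the linearization theorem holds on a symmetric space of compact type exactly when the space is irreducible.

### Method

The commutator of a small rotation and a translation is a shorter translation. Using this, we descend in scale by a factor $\sigma$ while multiplying word lengths by a constant independent of $\sigma$. Rescaling multiplies the Hölder seminorm of a derivative by $\sigma^\alpha$. For small $\sigma$ the nonlinearity therefore decays, and $\Gamma$ contains approximate Euclidean motions at every point and every scale. This forces invariant measures to be regular.

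Contraction of commutators goes back to Bieberbach and Zassenhaus. It underlies the Solovay–Kitaev algorithm [DN], and it was used for analytic maps in [G, LR]. The $C^{1+\alpha}$ renormalization in Section 2 is the main new step. Other borrowed ideas are credited where they occur.

## 2. Euclidean motions at every scale

In Sections 2 and 3 we assume only the hypotheses of Theorem B, which follow from those of Theorem A. Throughout, $\Gamma=\langle f_1,\dots,f_m\rangle$.

Let $K_y\subset SO(T_yM)$ be the identity component of the stabilizer of $y$ in $G$. By transitivity, each pair $(T_yM,K_y)$ can be identified with one fixed pair $(\mathbb R^d,K)$. Write $B_t$ for the closed ball of radius $t$ about $0$, and $[\,\cdot\,]_\alpha$ for the Hölder seminorm. A set $A$ is *$t$-dense in* $B$ if every point of $B$ is within $t$ of a point of $A$.

**Lemma 2.1.** *There is an integer $N$, depending only on $K$, with the following property. For every sufficiently small $\sigma>0$ there are $k_1,\dots,k_N\in K$ with $\|k_j-1\|\le\sigma$ such that, whenever $A$ is $\sigma/4$-dense in $B_1$, the set*
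$$\Big\{\sum_{j=1}^N(k_j-1)a_j:\ a_j\in A\Big\}$$
*is $\sigma^2/8$-dense in $B_\sigma$.*

*Proof.* Let $X_1,\dots,X_J$ be a basis of the Lie algebra of $K$, with $\|X_j\|=1$. The $X_j$ are skew-symmetric, so a vector orthogonal to all their images is fixed by $K$, and hence is zero. Thus $(a_j)\mapsto\sum X_ja_j$ maps onto $\mathbb R^d$.

Put $b=\sigma/(2J)$ and $k_j=\exp(bX_j)$. Then $\|k_j-1\|\le b$, and $(k_j-1)/b\to X_j$ as $\sigma\to0$. So there is $c>0$, independent of small $\sigma$, with
$$\sum_{j\le J}(k_j-1)B_1\supset B_{c\sigma}.$$
Since $Jb\sigma/4=\sigma^2/8$, the set $S=\sum_{j\le J}(k_j-1)A$ is $\sigma^2/8$-dense in $B_{c\sigma}$.

Let $l=\lceil2/c\rceil$ and assume $\sigma\le4c$. Given $z\in B_\sigma$, choose $s_1,\dots,s_l\in S$ successively so that
$$|s_1+\dots+s_i-iz/l|\le\sigma^2/8.$$
This is possible because the vector to be approximated at each step has length at most $\sigma/l+\sigma^2/8\le c\sigma$. Take $N=Jl$, and repeat the list $k_1,\dots,k_J$ a total of $l$ times. ∎

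Put $T=12N+4$ and assume $2\sigma T\le1$. Below, $C_N$ denotes constants depending only on $N$. In particular, they do not depend on $\sigma$.

Call a $C^{1+\alpha}$ map $F:B_T\to\mathbb R^d$ *admissible* if $|F(0)|\le2$ and $\|DF-1\|\le2\sigma$ everywhere. Such a map is injective and moves points by at most $3$. By the contraction principle its inverse is defined on $B_{T-3}$. Both $F$ and $F^{-1}$ are $2$-Lipschitz.

Consequently, any composition $F$ of at most $4N$ admissible maps $F_i$ or their inverses is defined on $B_1$. By the chain rule,
$$[DF]_\alpha\le C_N\max_i[DF_i]_\alpha\quad\text{on }B_1.\tag{2.1}$$

Given $\rho_0,\theta>0$, set
$$\rho_n=\sigma^n\rho_0,\qquad\theta_n=2^{-n}\theta,\qquad\chi_{y,n}(z)=\exp_y(\rho_nz).$$
These charts are used only within the injectivity radius. A *level $n$ map at $y$* is a map $\chi_{y,n}^{-1}\,w\,\chi_{y,n}$, with $w\in\Gamma$, that is defined on $B_T$.

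**Proposition 2.2.** *There is $\sigma>0$, depending only on $K$ and $\alpha$, with the following property. For every $0<\theta\le\sigma^2/(96NT)$ and every sufficiently small $\rho_0$, there is $\varepsilon>0$ such that, if $d_{C^{1+\alpha}}(f_i,R_i)<\varepsilon$ for $i\le m$, then the following hold for all $y\in M$ and $n\ge0$.*

**(T$_n$)** *For every $a\in B_1$ there is a level $n$ map $U$ at $y$ with*
$$|U(0)-a|\le\sigma/4,\qquad\|DU-1\|\le\theta_n,\qquad[DU]_\alpha\le\sigma\theta_n.$$

**(R$_n$)** *For every $j\le N$ there is a level $n$ map $V_j$ at $y$ with*
$$|V_j(0)|\le1,\qquad\|DV_j-k_j\|\le5\theta-4\theta_n,\qquad[DV_j]_\alpha\le\sigma\theta_n.$$

*Proof.* **Level $0$.** Choose Killing fields $Y_a$ in the Lie algebra of $G$, depending linearly on $a$, with $Y_a(y)=a$. In the chart $\chi_{y,0}$, the isometry $\exp(\rho_0Y_a)$ tends to the translation $z\mapsto z+a$ as $\rho_0\to0$. The convergence is in $C^2(B_T)$ and is uniform for $a\in B_1$. The elements $k_j\in K_y$ are exactly linear in this chart.

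So, for small $\rho_0$, elements of $G$ satisfy the inequalities in (T$_0$) and (R$_0$) with half the stated bounds. By conjugation in $G$, the same $\rho_0$ works for every $y$.

Now choose finitely many words in the $R_i^{\pm1}$ that form a sufficiently dense subset of $G$ in the $C^2$ topology. As $\varepsilon\to0$, the same words in the $f_i^{\pm1}$ converge to them in $C^{1+\alpha}$, because the $R_i$ are smooth. This proves (T$_0$) and (R$_0$).

**Changing level.** Assume (T$_n$) and (R$_n$). All the maps they provide are admissible. If $U$ is the map provided for $a$, then
$$|U^{-1}(a)|\le2|a-U(0)|\le\sigma/2,\qquad\|D(U^{-1})-1\|\le\frac{\theta_n}{1-\theta_n}.\tag{2.2}$$

Let $F$ be a composition of at most $4N$ of these maps and their inverses. The corresponding level $n+1$ map is $z\mapsto\sigma^{-1}F(\sigma z)$. It is defined on $B_T$, since $\sigma T\le1$. This rescaling divides $F(0)$ by $\sigma$ and preserves uniform bounds on the derivative.

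By (2.1), the derivative of the rescaled map has Hölder seminorm at most $C_N\sigma^\alpha\cdot\sigma\theta_n$. We choose $\sigma$ so that $C_N\sigma^\alpha\le1/2$. The third inequality in (T$_{n+1}$) and (R$_{n+1}$) then holds for every such composition.

**Rotations.** Take $U$ from (T$_n$) for $a=V_j(0)$, and put $F=U^{-1}V_j$. By (2.2), $|F(0)|\le\sigma/2$ and $\|DF-DV_j\|\le2\theta_n$. Hence
$$\|DF-k_j\|\le5\theta-2\theta_n=5\theta-4\theta_{n+1}.$$
Rescaling $F$ proves (R$_{n+1}$).

**Translations.** Fix $a\in B_1$. By Lemma 2.1 there are maps $U_1,\dots,U_N$ from (T$_n$) with
$$\Big|\sum_j(k_j-1)U_j(0)-\sigma a\Big|\le\sigma^2/8.$$
Let $F$ be the composition of the $N$ commutators $V_jU_jV_j^{-1}U_j^{-1}$.

The map $U_j$ is uniformly within $T\theta$ of $z\mapsto z+U_j(0)$. The map $V_j$ is uniformly within $5T\theta$ of $z\mapsto k_jz+V_j(0)$. These model maps are isometries. Therefore the same bounds hold for the inverses, and errors add under composition. The commutator of the two model maps is the translation by $(k_j-1)U_j(0)$. Thus
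$$|F(0)-\sigma a|\le\sigma^2/8+12NT\theta\le\sigma^2/4.$$

It remains to bound $DF-1$. At any point, the derivative of the $j$th commutator has the form $P_1Q_1P_2^{-1}Q_2^{-1}$, where the $P_i$ are values of $DV_j$ and the $Q_i$ are values of $DU_j$. By the Hölder bounds, these differ from $P=DV_j(0)$ and $Q=DU_j(0)$ by at most $T\sigma\theta_n$. Moreover,
$$\|PQP^{-1}Q^{-1}-1\|\le2\,\|P-1\|\,\|Q-1\|\,\|P^{-1}Q^{-1}\|\le16\sigma\theta_n.$$
Hence $\|DF-1\|\le C_N\sigma\theta_n$. This is at most $\theta_{n+1}$ if $\sigma$ is small in terms of $N$. Rescaling $F$ proves (T$_{n+1}$). ∎

From now on $\sigma$ is fixed, and $\beta\in(0,1)$ is defined by $\sigma^\beta=1/2$. We remain free to take $\theta$ small, at the cost of decreasing $\rho_0$ and $\varepsilon$.

**Definition.** A linear isomorphism $L:T_xM\to T_yM$ is a *limit derivative* if there are $w_n\in\Gamma$ such that the maps
$$W_n=\chi_{y,n}^{-1}\,w_n\,\chi_{x,n}$$
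are defined on $B_4$ and satisfy $|W_n(0)|\le1/2$ for all large $n$, and $DW_n\to L$ uniformly on $B_4$.

**Proposition 2.3.**

(a) *For all $x\in M$ and $g\in G$ there is a limit derivative $L:T_xM\to T_{gx}M$ with $\|L-D_xg\|\le9\theta$.*

(b) *If $0<\operatorname{dist}(x,y)\le\rho_0$, there is a limit derivative $L:T_xM\to T_yM$ with*
$$\|L-D_x(\exp_y^{-1})\|\le C\operatorname{dist}(x,y)^\beta,$$
*where $C$ does not depend on $x$ and $y$.*

*Proof.* Suppose that $w\in\Gamma$, that $\operatorname{dist}(wx,y)\le\rho_k$, and that $L_0=D_x(\exp_y^{-1}\circ\, w)$ is within $1/4$ of a linear isometry. We claim that there is a limit derivative $L$ with $\|L-L_0\|\le8\theta_k$.

Set $w_k=w$. Given $w_j$ with $a=\chi_{y,j}^{-1}(w_jx)\in B_1$, let $u_j\in\Gamma$ be the element provided by (T$_j$) at $y$ for $a$. Put $w_{j+1}=u_j^{-1}w_j$. By (2.2),
$$\operatorname{dist}(w_{j+1}x,y)\le\rho_{j+1}/2,$$
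so the construction continues.

Write $\Psi_j=\exp_y^{-1}\circ\, w_j\circ\exp_x$. Take $n$ so large that $\Psi_k$ is defined on $B_{4\rho_n}$ and satisfies $\|D\Psi_k\|\le3/2$ there. We show by induction on $j=k,\dots,n$ that $\Psi_j$ is defined on this ball and that
$$\|D\Psi_j\|\le\tfrac32\prod_{k\le i<j}(1+2\theta_i)\le2.$$
Indeed, this bound gives $\Psi_j(B_{4\rho_n})\subset B_{9\rho_j}$. Since $9\le T-3$, we may apply (2.2) to $u_j^{-1}$ on this image. This gives the next step of the induction, and also
$$\|D\Psi_{j+1}-D\Psi_j\|\le4\theta_j\quad\text{on }B_{4\rho_n}.$$

It follows that $D\Psi_j(0)$ converges to some $L$ with $\|L-L_0\|\le8\theta_k$. In particular, $L$ is invertible. For each fixed $j$, continuity of $D\Psi_j$ at $0$ gives
$$\limsup_{n\to\infty}\ \sup_{B_{4\rho_n}}\|D\Psi_n-L\|\le16\theta_j.$$
Letting $j\to\infty$ proves the claim.

For (a), take $y=gx$ and $k=0$. We need $w$ so $C^1$-close to $g$ that $\operatorname{dist}(wx,y)\le\rho_0$ and $\|L_0-D_xg\|\le\theta$. As at level $0$ above, one finite set of words serves for all $g$ and $x$ once $\varepsilon$ is small.

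For (b), take $w=\mathrm{id}$ and $k$ with $\rho_{k+1}<\operatorname{dist}(x,y)\le\rho_k$. Then use $\theta_k=\theta(\rho_k/\rho_0)^\beta$. ∎

## 3. Invariant measures are regular

Let $X$ be either $M$ or $\mathbb PTM$. Its fibre $X_x$ over $x$ is a point or $\mathbb P(T_xM)$, respectively. For a linear isomorphism $L:T_xM\to T_yM$ and a finite measure $\nu$ on $X_x$, put
$$L\cdot\nu=|\det L|^{-1}L_*\nu.$$
An affine map with linear part $L$ sends $\mathrm{Leb}\otimes\nu$ to $\mathrm{Leb}\otimes(L\cdot\nu)$. We write $|\nu|$ for total mass.

**Proposition 3.1.** *Let $\hat\mu$ be a $\Gamma$-invariant probability measure on $X$, with projection $\mu$ to $M$. There are nonzero finite measures $\nu_x$ on $X_x$, defined for every $x\in M$, such that:*

(a) *$\nu_y=L\cdot\nu_x$ for every limit derivative $L:T_xM\to T_yM$;*

(b) *$\nu_{f(x)}=D_xf\cdot\nu_x$ for every $C^1$ diffeomorphism $f$ that preserves $\hat\mu$;*

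(c) *$d\mu=|\nu_x|\,d\mathrm{vol}(x)$, and this density is positive and $\beta$-Hölder.*

*Proof.* Pull $\hat\mu$ back by the natural lift of $\chi_{x,n}$ and multiply by $\rho_n^{-d}$. This gives a measure $\hat\mu_{x,n}$ on $T_xM\times X_x$. Call $\nu$ the *tangent at $x$* if $\hat\mu_{x,n}\to\mathrm{Leb}\otimes\nu$ vaguely over the open unit ball.

**A tangent exists somewhere.** For $\phi\in C(X)$, let $\mu_\phi$ be the projection of $\phi\hat\mu$ to $M$. Fix a countable dense set of functions $\phi$ that contains $1$. By Lebesgue's differentiation theorem there are a point $x_0$ and numbers $c_\phi$ such that
$$|\mu_\phi-c_\phi\mathrm{vol}|\big(B(x_0,t)\big)=o(t^d)$$
for all these $\phi$. The measures $\hat\mu_{x_0,n}$ are therefore locally bounded. For $\psi\in C_c(T_{x_0}M)$, each of their limit points gives $\psi\otimes\phi|_{X_{x_0}}$ the integral $c_\phi\int\psi$. So the limit point is unique and translation invariant. Thus
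$$\hat\mu_{x_0,n}\to\mathrm{Leb}\otimes\nu_{x_0}$$
over all of $T_{x_0}M$, where $\nu_{x_0}$ is finite and for now possibly zero.

**Transport.** Suppose that diffeomorphisms $w_n$ preserve $\hat\mu$, and that $W_n=\chi_{y,n}^{-1}w_n\chi_{x,n}$ converges in $C^1(B_4)$ to an invertible affine map $W(z)=Lz+c$. Suppose also that $\hat\mu_{x,n}\to\mathrm{Leb}\otimes\nu$ over an open set $O\subset B_4$. Then
$$\hat\mu_{y,n}\to\mathrm{Leb}\otimes(L\cdot\nu)\quad\text{over }W(O).\tag{3.1}$$
To see this, note that the lift of $W_n$ carries $\hat\mu_{x,n}$ over $O$ to $\hat\mu_{y,n}$ over $W_n(O)$. A test function with compact support over $W(O)$ is supported over $W_n(O)$ for large $n$. Its pullbacks converge uniformly and are supported in a fixed compact set over $O$. This gives (3.1). The same argument applies along subsequences.

**Tangents exist everywhere.** Given $y$, take a limit derivative $L:T_{x_0}M\to T_yM$ from Proposition 2.3(a). Every subsequence of the associated maps $W_n$ has a further subsequence converging to some $Lz+c$ with $|c|\le1/2$. Since $L$ is within $9\theta$ of an isometry, the image of the interior of $B_4$ under this map contains $B_1$. By (3.1), the tangent $\nu_y$ exists and equals $L\cdot\nu_{x_0}$.

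For (a), apply (3.1) along a subsequence, with $O$ the open unit ball, and compare the two limits near $c$. For (b), do the same with $w_n=f$.

For (c), observe that at every $y$,
$$\frac{\mu(B(y,\rho_n/2))}{\mathrm{vol}(B(y,\rho_n/2))}\longrightarrow|\nu_y|<\infty.$$
For a singular measure this ratio tends to infinity almost everywhere with respect to that measure. So $\mu$ has no singular part, and its density is $|\nu_y|$.

By (a), $|\nu_y|=|\det L|^{-1}|\nu_x|$ for every limit derivative $L$. Proposition 2.3(a) now shows that all these masses are comparable, and hence nonzero. Proposition 2.3(b) shows that they are $\beta$-Hölder. ∎

**Proof of Theorem B.** By Proposition 2.3(a) there is a limit derivative $L$ from any point $x$ to any point $y$. The associated elements satisfy $w_nx\to y$. This proves (1).

For (2), suppose that $A$ is invariant, $x$ is a density point of $A$, and $y$ is a density point of its complement. The sets $W_n(B_4\cap\chi_{x,n}^{-1}A)$ lie in a fixed ball, and their measures tend to $|\det L|\,\mathrm{Leb}(B_4)>0$. Up to null sets they lie in $\chi_{y,n}^{-1}A$. This contradicts the choice of $y$.

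For (3), apply Proposition 3.1(c). The ratio of two invariant densities is a continuous invariant function, so it is constant by (1). ∎

## 4. From exponents to invariant measures

We now prove Theorem A. Condition (3) makes all exponents vanish, so it implies (1). This section proves that (1) implies (2). The argument is a form of the invariance principle of Ledrappier [L] and Avila–Viana [AV]. We include a proof because the supremum in (1) need not be attained.

Let $\omega_1,\omega_2,\dots$ be the random indices. Write $\omega^n=(\omega_1,\dots,\omega_n)$ and $F_n=f_{\omega_n}\circ\cdots\circ f_{\omega_1}$. Let $H$ denote Shannon entropy and $I$ mutual information.

**Lemma 4.1.** *Let $X$ be $M$ or $\mathbb PTM$. Suppose that for each $\delta>0$ there is a random point $\xi_0\in X$, independent of the indices, with*
$$\limsup_{n\to\infty}\tfrac1nI(\omega^n;F_n\xi_0)\le\delta.$$
*Then $f_1,\dots,f_\ell$ preserve a common probability measure on $X$.*

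*Proof.* Let $\xi_k=F_k\xi_0$ have law $\eta_k$, and put $I_n=I(\omega^n;\xi_n)$. The maps are invertible, and $\omega_n$ is independent of $(\omega^{n-1},\xi_{n-1})$. So the chain rule gives
$$I_n=I(\omega_n;\xi_n)+I(\omega^{n-1};\xi_n\mid\omega_n)=I(\omega_n;\xi_n)+I_{n-1}.$$
By Pinsker's inequality,
$$I(\omega_k;\xi_k)\ge\tfrac12p_i\|(f_i)_*\eta_{k-1}-\eta_k\|^2$$
for each $i$, in the total variation norm. Hence $\bar\eta=\frac1n\sum_{k=0}^{n-1}\eta_k$ satisfies
$$\|(f_i)_*\bar\eta-\bar\eta\|\le\frac2n+\Big(\frac{2I_n}{np_i}\Big)^{1/2}.$$
The right side can be made arbitrarily small for all $i$ at once. A weak limit of the resulting measures is invariant. ∎

Let $\mu$ be an ergodic stationary measure. Let $x_0$ have law $\mu$, independently of the indices, and put $x_n=F_nx_0$. We claim that
$$I(\omega^n;x_n)\le C+d\,\mathbb E\log^+\|(D_{x_0}F_n)^{-1}\|,\tag{4.1}$$
where $C$ depends only on $M$.

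The proof is that of Ruelle's inequality. Let $Q_t$ be a Borel nearest-point map from $M$ to a maximal $t$-separated set. Stationarity and independence give $H(Q_tx_n)=H(Q_tx_0\mid\omega^n)$. Therefore
$$I(\omega^n;Q_tx_n)=H(Q_tx_0\mid\omega^n)-H(Q_tx_n\mid\omega^n)\le H(Q_tx_0\mid Q_tx_n,\omega^n).$$

Given $\omega^n$ and $Q_tx_n$, the point $x_0$ lies in a ball of radius $bt$, where $b$ is the supremum of $\|D(F_n^{-1})\|$ on $B(Q_tx_n,t)$. So $Q_tx_0$ can take at most $C'\max(1,b)^d$ values. Now let $t\to0$ with $n$ fixed. Then $b\to\|(D_{x_0}F_n)^{-1}\|$ uniformly. Mutual information is lower semicontinuous under convergence in law, so (4.1) follows.

Dividing (4.1) by $n$ gives
$$\limsup_{n\to\infty}\tfrac1nI(\omega^n;x_n)\le d\max(0,-\lambda_d(\mu)).\tag{4.2}$$

Assume (1). By (4.2) and Lemma 4.1, the maps $f_1,\dots,f_\ell$ preserve a common probability measure on $M$. By Proposition 3.1 it has a positive continuous density. The Jacobians of all compositions are thus bounded above and below. Hence $\sum_j\lambda_j(\mu)=0$ for every ergodic stationary $\mu$. In particular,
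$$\lambda_d(\mu)\le0,\qquad\lambda_1(\mu)-\lambda_d(\mu)\le d\,|\lambda_d(\mu)|.$$

Now let $\xi_0$ be a uniformly distributed line in $T_{x_0}M$. Conditionally on $(\omega^n,x_n)$, the line $\xi_n$ has the law of the image of the uniform measure under $A=D_{x_0}F_n$. The density of this law is at most $(\|A\|\,\|A^{-1}\|)^d$. Conditional mutual information is at most the mean relative entropy of this law with respect to the uniform measure. So
$$I(\omega^n;\xi_n\mid x_n)\le d\,\mathbb E\log\big(\|A\|\,\|A^{-1}\|\big).$$
Together with (4.2), this gives
$$\limsup_{n\to\infty}\tfrac1nI(\omega^n;\xi_n)\le(d+d^2)\,|\lambda_d(\mu)|.$$
By (1), the right side can be made arbitrarily small. Lemma 4.1 now gives (2).

## 5. An invariant Hölder metric

From here on we use the irreducibility of $K$. For a nonzero finite measure $\nu$ on $\mathbb P(\mathbb R^d)$, put
$$\operatorname{Stab}(\nu)=\{L:L\cdot\nu=\nu\}=\{L:|\det L|=1,\ L_*\nu=\nu\}.$$

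**Lemma 5.1.** *For every $\kappa>0$ there is $\eta>0$ with the following property. If $\operatorname{Stab}(\nu)$ is $\eta$-dense in $K$, then it preserves a Euclidean norm whose ratio to the standard norm lies in $[e^{-\kappa},e^\kappa]$.*

*Proof.* Otherwise there are counterexamples $\nu_n$ of mass one with $\eta_n\to0$. Passing to a subsequence, $\nu_n\to\nu$, and $\nu$ is $K$-invariant.

Let $v\ne0$ and let $W$ be a proper subspace. By irreducibility, $\{k\in K:kv\in W\}$ is a proper analytic subset of the connected group $K$. It therefore has Haar measure zero. By Fubini's theorem, $\nu$ gives zero mass to every proper projective subspace.

We next use an argument of Furstenberg [F]. Suppose that $\operatorname{Stab}(\nu_n)$ is not compact. Then it contains a sequence $L_j$ such that $L_j/\|L_j\|$ tends to a nonzero singular matrix $A$, and $L_j(\ker A)$ tends to a subspace $W$. It follows that $\nu_n$ is supported on $\mathbb P(\operatorname{im}A)\cup\mathbb PW$. If this happened for infinitely many $n$, then $\nu$ would also be supported on two proper subspaces, which is impossible.

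Thus $\operatorname{Stab}(\nu_n)$ is compact for large $n$. It preserves a positive definite quadratic form $q_n$ of trace $d$. Every limit point of $(q_n)$ is $K$-invariant, so by irreducibility it is the standard form. This contradicts the choice of the $\nu_n$. ∎

**Proposition 5.2.** *Let $\kappa>0$. If $\theta$ is small enough, then condition (2) implies that $f_1,\dots,f_\ell$ preserve a $\beta$-Hölder Riemannian metric $q$ with*
$$e^{-2\kappa}|v|\le|v|_q\le e^{2\kappa}|v|.$$

*Proof.* Apply Proposition 3.1 to the measure given by (2), and fix $o\in M$. By Propositions 2.3(a) and 3.1(a), the group $\operatorname{Stab}(\nu_o)$ is $9\theta$-dense in $K_o$. Let $q_o$ be the invariant form given by Lemma 5.1.

For $y\in M$, define $q_y=L_*q_o$, where $L:T_oM\to T_yM$ is any linear isomorphism with $L\cdot\nu_o=\nu_y$. Two choices of $L$ differ by an element of $\operatorname{Stab}(\nu_o)$, so $q_y$ is well defined. By Proposition 2.3(a), such an $L$ exists within $9\theta$ of an isometry. This gives the stated bounds.

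By construction, every linear isomorphism $L$ with $L\cdot\nu_x=\nu_y$ carries $q_x$ to $q_y$. Proposition 3.1(b) therefore shows that each $f_i$ preserves $q$. Proposition 2.3(b) shows that $q$ is $\beta$-Hölder. ∎

## 6. The conjugacy

Let $\Lambda$ be the group of $C^1$ diffeomorphisms that preserve $q$. It contains $f_1,\dots,f_\ell$. The regularity statement in the next lemma is classical; see [T].

**Lemma 6.1.** *The group $\Lambda$ is bounded in $C^{1+\beta}$, compact in the $C^1$ topology, and transitive on $M$.*

*Proof.* Let $a\in\Lambda$ and $x\in M$, and put $F=\exp_{ax}^{-1}\circ\, a\circ\exp_x$, using the exponential maps of the original metric. Identify the two tangent spaces, with their $q$ inner products, with $\mathbb R^d$ in such a way that $DF(0)=1$. All estimates below are uniform in $a$ and $x$.

On a ball of uniform radius, $\|D(F^{\pm1})(z)\|\le1+C|z|^\beta$. So $F$ changes squared distances between points of $B_t$ by $O(t^{2+\beta})$. By polarization,
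$$\langle Fz,Fz'\rangle=\langle z,z'\rangle+O(t^{2+\beta})\qquad(z,z'\in B_t).$$
Let $A_t$ be the matrix with rows $F(te_j)/t$. Taking $z'=te_j$ gives
$$A_tF(z)=z+O(t^{1+\beta})\quad\text{on }B_t.$$
Since $F(B_{t/2})\supset B_{t/4}$, we obtain $\|A_t-A_{t/2}\|=O(t^\beta)$. Also $A_t\to1$ as $t\to0$. Hence $A_t=1+O(t^\beta)$, and $F(z)=z+O(|z|^{1+\beta})$.

In a fixed finite atlas this says
$$|a(x+z)-a(x)-D_xa\,z|\le C|z|^{1+\beta}.$$
Comparing the expansions at $x$ and $x'$ on a ball of radius $2|x-x'|$ gives $\|D_xa-D_{x'}a\|\le C|x-x'|^\beta$.

Compactness follows from the Arzelà–Ascoli theorem. The orbits of $\Lambda$ are closed, and they are dense by Theorem B. So $\Lambda$ is transitive. ∎

Fix a smooth embedding of $M$ as a spanning subset of a Euclidean space $E$, in such a way that $\mathrm{Iso}$ acts by orthogonal maps of $E$. Finitely many eigenspaces of the Laplacian provide one. Let $P_M$ and $P_{\mathrm{Iso}}$ be the nearest-point retractions onto $M\subset E$ and $\mathrm{Iso}\subset\operatorname{End}(E)$. In the rest of this section, constants depend only on this embedding.

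Let $\delta>0$ be small. Every element of $\Lambda$ is $e^{4\kappa}$-bi-Lipschitz for the original metric. By the Arzelà–Ascoli and Myers–Steenrod theorems, we can choose $\kappa=\kappa(M,\delta)$ so that every such map is uniformly within $\delta$ of an element of $\mathrm{Iso}$. The constants are thus chosen in the order $\delta,\kappa,\theta,\rho_0,\varepsilon$.

The next two lemmas use the averaging method of Grove, Karcher and Ruh [GKR]. Integrals over compact groups are taken with respect to Haar probability measure.

**Lemma 6.2.** *There is a continuous homomorphism $\pi:\Lambda\to\mathrm{Iso}$ with $\|\pi(a)-a\|_{C^0}\le C\delta$ for all $a\in\Lambda$.*

*Proof.* By restriction to $M$, regard $\operatorname{End}(E)$ as a finite-dimensional subspace of $C^0(M,E)$. Compose a bounded linear projection onto this subspace with $P_{\mathrm{Iso}}$. This gives a continuous map $\phi:\Lambda\to\mathrm{Iso}$ with $\|\phi(a)-a\|_{C^0}\le C\delta$. Its defect
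$$\tau=\sup_{a,b}\|\phi(ab)-\phi(a)\phi(b)\|$$
is $O(\delta)$.

Put $c(a,b)=\phi(ab)\phi(b)^{-1}$ and $\psi(a)=\int c(a,b)\,db$. We have $c(aa',b)=c(a,a'b)\,c(a',b)$. By invariance of Haar measure,
$$\psi(aa')-\psi(a)\psi(a')=\int\big(c(a,a'b)-\psi(a)\big)\big(c(a',b)-\psi(a')\big)\,db.$$
The right side has norm at most $4\tau^2$.

Also, $\psi(a)$ is an average of points of the submanifold $\mathrm{Iso}$ that lie within $\tau$ of $\phi(a)$. So $\psi(a)$ is within $O(\tau^2)$ of $\mathrm{Iso}$. Thus $P_{\mathrm{Iso}}\circ\psi$ is continuous, lies within $O(\tau)$ of $\phi$, and has defect $O(\tau^2)$. For small $\delta$, the iterates of this operation converge uniformly to the required homomorphism. ∎

**Lemma 6.3.** *Let $\Lambda'$ be a closed transitive subgroup of $\Lambda$. Then*
$$h_{\Lambda'}(x)=P_M\Big(\int_{\Lambda'}\pi(a)^{-1}a(x)\,da\Big)$$
*is a $C^1$ diffeomorphism, and $h_{\Lambda'}\circ b=\pi(b)\circ h_{\Lambda'}$ for all $b\in\Lambda'$.*

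*Proof.* The integral is a $C^1$ function of $x$ and lies within $C\delta$ of $x$. So $h_{\Lambda'}$ is well defined, $C^1$, and homotopic to the identity. The intertwining relation follows from invariance of Haar measure and equivariance of $P_M$.

A map homotopic to the identity of a closed manifold is onto. By Sard's theorem, $h_{\Lambda'}$ has a regular point. By the intertwining relation and transitivity, every point is regular. So $h_{\Lambda'}$ is a covering map. It is onto on fundamental groups, and hence it is a diffeomorphism. ∎

The map $h=h_\Lambda$ satisfies $hf_ih^{-1}=\pi(f_i)\in\mathrm{Iso}$ for all $i\le\ell$. This proves that (2) implies (3).

## 7. Regularity of the conjugacy

The group $\mathrm{Iso}^\circ$ is semisimple. Indeed, the value of a central Killing field at any point $y$ is fixed by $K_y$, so the field vanishes. Give $\mathrm{Iso}^\circ$ a bi-invariant metric. We recall the Solovay–Kitaev lemma [DN] with its proof.

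**Lemma 7.1.** *There are $t_0,A,C>0$ such that, if $S\subset\mathrm{Iso}^\circ$ is $t_0$-dense, then for every $n\ge1$ the words of length at most $Cn^A$ in $S\cup S^{-1}$ are $e^{-n}$-dense.*

*Proof.* Choose a basis of the Lie algebra of the form $[Y_j,Z_j]$, $j\le D$. An element within $t$ of the identity equals $\exp\sum c_j[Y_j,Z_j]$ with $c_j=O(t)$. Up to an error $O(t^{3/2})$, it is the product of the commutators of $\exp(t^{1/2}Y_j)$ and $\exp(c_jt^{-1/2}Z_j)$. Moving each of these $2D$ elements by at most $t$ changes the product by $O(t^{3/2})$.

So, for small $t$, if the words of length at most $l$ are $t$-dense, then those of length at most $(4D+1)l$ are $t^{5/4}$-dense. Iterating proves the lemma. ∎

Fix finitely many words in the $R_i^{\pm1}$ whose values form a $t_0/2$-dense subset of $\mathrm{Iso}^\circ$. For $i\le m$, put $R_i'=\pi(f_i)$. It is within $C(\delta+\varepsilon)$ of $R_i$.

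For small $\delta$ and $\varepsilon$, each $R_i'$ lies in the same component of $\mathrm{Iso}$ as $R_i$, and the same words in the $R_i'$ are $t_0$-dense in $\mathrm{Iso}^\circ$. By Lemma 7.1, the $R_i'$ generate the same closed group as the $R_i$. In particular, $\Lambda_0=h^{-1}\mathrm{Iso}^\circ h$ is a closed transitive subgroup of $\Lambda$.

Suppose now that $f_1,\dots,f_m$ are $C^r$. It is enough to treat finite non-integer exponents $1<s<r$. We use two standard inequalities for Hölder norms [H, Theorems A.5 and A.8]. The first is
$$\|u\|_{C^s}\le C\|u\|_{C^0}^{1-s/r}\|u\|_{C^r}^{s/r}.\tag{7.1}$$
The second holds for maps $u,v:M\to M\subset E$ in a fixed $C^1$-bounded set:
$$\|u\circ v\|_{C^r}\le C\big(\|u\|_{C^r}+\|v\|_{C^r}\big).\tag{7.2}$$

Let $b(n)$ be the largest $C^r$ norm of a word of length at most $n$ in $f_1^{\pm1},\dots,f_m^{\pm1}$. The whole group $\Gamma\subset\Lambda$ is $C^1$-bounded. So (7.2) gives $b(2n)\le2C\,b(n)$, and $b(n)$ grows at most polynomially.

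Let $g\in\mathrm{Iso}^\circ$. By Lemma 7.1 there are $w_n\in\Gamma$, of length $O(n^A)$, such that $\pi(w_n)$ is within $e^{-n}$ of $g$. Since $w_n=h^{-1}\pi(w_n)h$ and $h^{-1}$ is Lipschitz,
$$\|w_n-h^{-1}gh\|_{C^0}\le Ce^{-n},\qquad\|w_n\|_{C^r}\le Cn^{A'},$$
with constants independent of $g$ and $n$. By (7.1),
$$\|w_{n+1}-w_n\|_{C^s}\le Cn^{A'}e^{-n(1-s/r)}.$$
This is summable. Hence $\Lambda_0$ is a bounded subset of $C^s$.

The formula in Lemma 6.3 now shows that $h_0=h_{\Lambda_0}$ is $C^s$. The map $h\circ h_0^{-1}$ commutes with the smooth transitive action of $\mathrm{Iso}^\circ$, so it is $C^\infty$. Therefore $h$ is $C^s$. This completes the proof of Theorem A. ∎

## 8. Proof of Theorem C

**Part (1).** The universal cover of $M$ is a nontrivial product. The Lie algebra of $\mathrm{Iso}^\circ$ splits accordingly as $\mathfrak g_1\oplus\mathfrak g_2$. The compact connected normal subgroup $G_1$ with Lie algebra $\mathfrak g_1$ is not transitive. Let $\mathcal E\subset TM$ be the bundle tangent to its orbits. It is invariant under $\mathrm{Iso}^\circ$.

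Take a maximal torus of $\mathrm{Iso}^\circ$ containing $R_1$. In it, choose an element $R$ of finite order $k$ close to $R_1$. Choose a nonzero $Z\in\mathfrak g_1$ in the Lie algebra of this torus. The compact group $G_1\langle R\rangle$ is not transitive, so it preserves a nonconstant smooth function $\varphi$.

The vector field $\varphi Z$ is divergence free. Its flow is
$$\Phi_t(x)=\exp\big(t\varphi(x)Z\big)\,x,$$
and it commutes with $R$. For small $t>0$, set $f_1=\Phi_t\circ R$, and set $f_i=R_i$ for $i>1$.

The derivative $D_x\Phi_t$ is the derivative of the isometry $\exp(t\varphi(x)Z)$ plus $tZ\otimes d\varphi$. Here $Z$ lies in $\mathcal E$, and $d\varphi$ vanishes on $\mathcal E$. So each $Df_i$ preserves $\mathcal E$ and acts isometrically on both $\mathcal E$ and $TM/\mathcal E$. The derivatives of words and of their inverses therefore grow at most linearly in the length. All exponents vanish.

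The zero set of a nonzero Killing field is nowhere dense, so there is $x$ with $d_x\varphi\ne0$ and $Z(x)\ne0$. Choose $s$ with $\exp(sZ)x\ne x$. For large $n$, choose $x_n\to x$ with
$$knt\,\big(\varphi(x_n)-\varphi(x)\big)=s.$$
Since $f_1^{kn}=\Phi_{knt}$,
$$\operatorname{dist}(f_1^{kn}x_n,f_1^{kn}x)=\operatorname{dist}(\exp(sZ)x_n,x)\not\to0.$$
So the powers of $f_1$ are not equicontinuous, and $f_1$ is not topologically conjugate to an isometry.

**Part (2).** We use a Baire category version of the Anosov–Katok method. Let $\mathcal C$ be the closure in $\mathrm{Diff}^1(M)^m$ of the set of smooth simultaneous conjugates of $(R_i)$. It is a Baire space.

For $f\in\mathcal C$, let $\Delta_k(f)$ be the maximum of $\log\|D_xw\|$ over all $x\in M$ and all words $w$ of length at most $k$ in the $f_i^{\pm1}$. It is nonnegative, continuous in $f$, and subadditive in $k$.

The set $\{\inf_k\Delta_k/k=0\}$ is a $G_\delta$. It contains the smooth conjugates, so it is dense. All exponents vanish for tuples in this set. A tuple that is bi-Lipschitz conjugate to isometries has $\sup_k\Delta_k<\infty$. It therefore suffices to show that each open set $\{\sup_k\Delta_k>B\}$ is dense in $\mathcal C$.

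Fix $x_0\in M$. Its orbit under the group generated by the $R_i$ is infinite. For $y$ in this orbit, let $|y|$ be the least length of a word taking $x_0$ to $y$. Given $n$, choose $t$ so small that the balls $B(y,t)$ with $|y|\le n$ are embedded and disjoint.

Let $Z_y$ be the radial vector field $\zeta(|z|/t)\,z$ in normal coordinates at $y$. Here $\zeta$ is a fixed smooth function, supported in $[0,1)$ and equal to $1$ near $0$. The $C^1$ norms of the $Z_y$ are bounded independently of $t$, and $(R_i)_*Z_y=Z_{R_iy}$. Let $h_n$ be the time-one map of
$$Z=\sqrt n\sum_{|y|<n}\Big(1-\frac{|y|}n\Big)Z_y.$$

The fields $Z$ and $(R_i)_*Z$ commute, and their difference is $O(n^{-1/2})$ in $C^1$. The time-one map of this difference is $h_nR_ih_n^{-1}R_i^{-1}$. Hence $h_nR_ih_n^{-1}\to R_i$ in $C^1$.

On the other hand, let $|y|=n$ and let $w$ be a word in the $R_i^{\pm1}$ taking $y$ to $x_0$. The derivative of $h_nwh_n^{-1}$ at $y$ has norm $e^{\sqrt n}$. So $(R_i)$ is a limit of tuples in $\mathcal C$ along which $\sup_k\Delta_k\to\infty$. Conjugation by a fixed smooth diffeomorphism changes $\Delta_k$ by a bounded amount. The same is therefore true of every smooth conjugate of $(R_i)$, which proves the required density. ∎
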